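\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathrm H}
\newcommand{\Inf}{\mathrm I}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}

\title{Tight Space Bounds for Deterministic Connectivity\\ in Dynamic Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamic stream describes an $n$-vertex multigraph by a sequence of edge insertions and deletions. With randomization, $\widetilde O(n)$ bits suffice to decide whether the final graph is connected [Ahn, Guha, and McGregor, SODA 2012]. The deterministic complexity was unknown. The best lower bound, $\widetilde\Omega(n^{3/2})$, follows from recent work of Parter and Tzalik, who placed the size of deterministic connectivity oracles for $f$ edge failures between $\widetilde\Omega(f^{1/4}n)$ and $\widetilde O(f^{2/5}n)$.

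We show that the deterministic one-pass space complexity of connectivity with at most $f$ deletions is
\[
 \widetilde\Theta\bigl(\min\{f^{2/5}n,\;n^2\}\bigr).
\]
The lower bound holds for every multigraph oracle that can be built in polylogarithmically many passes within its own space, so the exponent $2/5$ is optimal for such oracles. Nearly quadratic space is needed even if all multiplicities stay polylogarithmic throughout the stream. In contrast, with unrestricted preprocessing we obtain multigraph oracles of $\widetilde O(n^{29/15})$ bits for any number of failures.
\end{abstract}

\section{Introduction}

A dynamic graph stream presents an undirected $n$-vertex multigraph as a sequence of edge insertions and deletions. An edge may be deleted only while a copy of it is present. An algorithm reads the stream once and must then say whether the resulting graph is connected. Ahn, Guha, and McGregor~\cite{AGM} solved this problem with a randomized linear sketch of $\widetilde O(n)$ bits. This paper determines how much space is needed \emph{without} randomization, as a function of $n$ and of the number $f$ of deletions.

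\smallskip\noindent\textbf{Deciding versus finding.}
If the algorithm must output a spanning forest, the answer is known: for simple graphs it is $\widetilde\Theta(\min\{f,n\}n)$ bits~\cite{CHHLT}. A deterministic algorithm that names edges can be forced to reveal more and more of the graph, by deleting the edges it names and asking again; see also~\cite{ACK}. An algorithm that only decides connectivity names no edges, so this argument does not apply to it.

Recent work on fault-tolerant oracles shows that the difference is real. An oracle encodes a graph $G$, later receives a set $F$ of at most $f$ edges of $G$, and decides whether $G-F$ is connected. For simple graphs, Khanna, Konrad, and Putterman~\cite{KKP} gave deterministic oracles of $\widetilde O(\sqrt f\,n)$ bits. Parter and Tzalik~\cite{PT} improved this to $\widetilde O(\min\{f^{2/5}n,n^{7/4}\})$, which is subquadratic for every $f$. They also proved a lower bound of $\widetilde\Omega(\min\{f^{1/4}n,n^{3/2}\})$. To our knowledge, this was also the best lower bound for streaming algorithms, and even for linear sketches.

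\begin{question}\label{q:one}
Can connectivity in dynamic streams be decided deterministically in $n^{2-\Omega(1)}$ space?
\end{question}

\smallskip\noindent\textbf{The exponent $2/5$.}
The oracle of~\cite{PT} combines two unrelated objects. A linear sketch of $\widetilde O(tn)$ bits detects cuts with up to about $t^2$ surviving edges. A sparsifier of $\widetilde O(n/\varepsilon^2)$ bits detects cuts with more than about $\varepsilon f$ surviving edges. Balancing the two gives $f^{2/5}$, and one might expect a more integrated construction to do better.

\begin{question}\label{q:two}
What is the right dependence on $f$?
\end{question}

\smallskip\noindent\textbf{Our Results.}
We answer both questions for streaming algorithms, up to polylogarithmic factors.

\begin{theorem}\label{thm:main}
For every $f\ge1$, the deterministic one-pass space complexity of deciding connectivity in dynamic multigraph streams with at most $f$ deletions is $\widetilde\Theta(\min\{f^{2/5}n,n^2\})$ bits. The algorithm also reports the connected components.
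\end{theorem}

The upper bound is a direct adaptation of~\cite{PT}. The lower bound is the main contribution. It holds even when all insertions come first and may be read several times.

\begin{theorem}\label{thm:passes}
Suppose that a deterministic algorithm with $s$ bits of memory makes $r$ passes over the edges of a multigraph, and that its final memory is a connectivity oracle for $f\ge1$ failures. Then $rs=\widetilde\Omega(\min\{f^{2/5}n,n^2\})$.
\end{theorem}

For the quadratic bound, small multiplicities are enough.

\begin{theorem}\label{thm:quadratic}
Every deterministic one-pass algorithm for connectivity needs $\Omega(n^2/\log^{12}n)$ bits, even on streams of length $\widetilde O(n^{5/2})$ in which all multiplicities are $O(\log^{18}n)$ at all times.
\end{theorem}

In particular, no deterministic linear sketch for such multigraphs, over any abelian group, beats the adjacency matrix by more than a polylogarithmic factor. Our proofs do not use the general reductions from streaming algorithms to linear sketches~\cite{LNW,JLY}, since the exponent $2/5$ requires sharp control of the stream length.

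Finally, the restriction on preprocessing in Theorem~\ref{thm:passes} cannot be dropped.

\begin{theorem}\label{thm:oracle}
Multigraphs with multiplicities $n^{O(1)}$ have deterministic oracles of $\widetilde O(n^{29/15})$ bits that report the connected components after any number of failures.
\end{theorem}

Thus subquadratic oracles, obtained in~\cite{PT} for simple graphs, exist for multigraphs too, but cannot be built with few passes in $n^{2-\Omega(1)}$ space. Theorem~\ref{thm:oracle} also shows that Theorem~\ref{thm:main} cannot be proved by splitting the stream between just two players.

\smallskip\noindent\textbf{Open problems.}
Our lower bounds use parallel edges, and we do not know whether Theorem~\ref{thm:quadratic} holds when the graph must stay simple. Nor do we close the gap between $n^{3/2}$ and $n^{7/4}$ for simple-graph oracles with unrestricted preprocessing.

\section{Preliminaries}

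\paragraph{Model and notation.}
A multigraph $G$ on $[n]$ is given by the multiplicities $G_e$ of the vertex pairs $e$. Updates and failures name edges by their endpoints. For $S\subseteq[n]$, a pair is \emph{crossing} if it has exactly one endpoint in $S$, and $\delta_G(S)$ is the multiset of crossing edges. Streams have length at most $n^c$ for a fixed $c\ge3$, and $n$ is sufficiently large. Space is the number of bits kept between updates; computation is unrestricted. A tilde hides factors polylogarithmic in $n$.

Entropy $\Ent$, mutual information $\Inf$, and relative entropy $\KL$ are measured in nats. For a real random variable, $\|\cdot\|_q$ is the $L^q$ norm. The following notion is from~\cite{PT}.

\begin{definition}[Cut domination]
A multigraph $G$ \emph{$S$-dominates} $G'$ if $G_e\ge G'_e$ for every crossing pair $e$, with strict inequality for at least one.
\end{definition}

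In this case, deleting $\delta_{G'}(S)$ is valid in both graphs, and it empties the cut only in $G'$.

\paragraph{Sparsifiers.}
An \emph{$\varepsilon$-sparsifier} is a weighted graph that approximates every cut within a factor $1\pm\varepsilon$. For multiplicities $n^{O(1)}$ and $\varepsilon\ge n^{-O(1)}$, one can be stored in $\widetilde O(n/\varepsilon^2)$ bits, by~\cite{BSS} and rounding of the weights. For an insertion-only stream, it can be maintained deterministically in the same space by merging and resparsifying along a binary tree, with accuracy $\varepsilon/O(\log n)$ per level; see~\cite{McG}.

\paragraph{Probabilistic tools.}
We use three standard inequalities. Let $\Phi$ be the standard normal distribution function.

\begin{fact}[Talagrand~\cite{Tal}]\label{f:tal}
Let $V$ be a real random variable with law $\nu$ and continuous distribution function $F$. Then $V^*=\sigma\Phi^{-1}(F(V))$ has law $\cN(0,\sigma^2)$, and $\E(V-V^*)^2\le2\sigma^2\KL(\nu\,\|\,\cN(0,\sigma^2))$.
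\end{fact}

Equip $\{\pm1\}^m\times\mathbb R^d$ with the product of the uniform and standard Gaussian measures. A sign vector $x$ is \emph{$\rho$-correlated} with $x^*$ if, given $x^*$, its coordinates are independent with means $\rho x_j^*$. For such an $x$ and an independent standard Gaussian vector $g$, put
\[
 (\mathsf T_{\rho,\lambda}\psi)(x^*,g^*)=\E\,\psi\bigl(x,\lambda g^*+\sqrt{1-\lambda^2}\,g\bigr).
\]

\begin{fact}[Hypercontractivity]\label{f:hyp}
Let $p\ge2$ and $0\le\lambda\le\rho=p^{-1/2}$. Then $\|\mathsf T_{\rho,\lambda}\psi\|_p\le\|\psi\|_2$. If $\E_g\psi(x,g)=0$ for every $x$, then $\|\mathsf T_{\rho,\lambda}\psi\|_p\le(\lambda/\rho)\|\psi\|_2$.
\end{fact}

The case $\lambda=\rho$ is the inequality of Bonami and Nelson; see~\cite[Chapters 9--11]{OD}. The rest follows from $\mathsf T_{\rho,\lambda}=\mathsf T_{\rho,\rho}\mathsf T_{1,\lambda/\rho}$, because the second factor multiplies the part of Hermite degree $j$ by $(\lambda/\rho)^j$.

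\begin{fact}[Freedman~\cite{Fre}]\label{f:fre}
Let $M_0=0,M_1,\dots$ be a martingale with increments of absolute value at most $K$, and let $V_j$ be the sum of the first $j$ conditional variances. Then
\[
 \Pr[\,|M_j|\ge a\text{ and }V_j\le v\text{ for some }j\,]\le2\exp\bigl(-a^2/(2v+2Ka)\bigr).
\]
\end{fact}

\section{Technical overview}

This section is informal and ignores polylogarithmic factors.

\subsection{Space upper bounds}

Both constructions follow the plan of~\cite{PT}: if one graph dominated another with the same encoding, two parts of the encoding would impose contradictory conditions on the extra crossing edges. When $f$ is unbounded, a sparsifier of the multigraph itself is too coarse for this purpose. For Theorem~\ref{thm:oracle} we instead sparsify the multiplicities \emph{modulo} numbers of all scales, and store explicitly the few pairs that are close to wrapping around. This forces much of the extra weight onto few pairs, whereas a linear sketch forces it to be spread out.

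\subsection{Space lower bounds}

Let $|A|=|B|=N$, and insert $T$ batches of edges, each a subset of $A\times B$. Fixing the memory after every batch leaves a large family $\cF_i$ of choices for batch $i$, and all combinations of these choices lead to the same memory. We seek $X_i,X_i'\in\cF_i$ such that $\sum_i(X_i-X_i')$ follows a sign pattern $\alpha\beta^{\mathsf T}$, which gives cut domination. As in the planted cut distribution of~\cite{PT}, one batch can hide a bias of about $1/\sqrt N$ per pair toward a random pattern. So we may hope to succeed with $T\approx\sqrt N$. The cut then has $f\approx N^{5/2}$ edges and the space is about $N=f^{2/5}$ per vertex.

\smallskip\noindent\textbf{Independent sampling is too noisy.}
If the batches are sampled independently, each entry of the sum has mean $T/\sqrt N$ and standard deviation $\sqrt T$. The mean wins only when $T\ge N$. The noise of different batches must therefore cancel, although the families $\cF_i$ are arbitrary and unrelated.

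\smallskip\noindent\textbf{A Gaussian reservoir.}
Take a Gaussian matrix $Z$ and a random $X\in\cF_i$, and draw $X'$ from the conditional law of $X$ given $X+Z$. Then $Z'=Z+X-X'$ is again Gaussian. Iterating this step makes the differences telescope, so their sum stays bounded. Walks with a Gaussian fixed point are known in online discrepancy~\cite{LSS,CGRT}.

To create a drift, we correlate $X$ with $x=(\alpha,\beta)$. Then $Z'$ is no longer Gaussian given $x$, and we subtract a correction $u$ to make it so. The sum of the differences is now a bounded term plus the sum of the corrections. The key point is that every entry of $u$ has root mean square only $1/\sqrt N$, comparable to its bias. Indeed, we construct $\alpha$ as one of $N$ independent measurements of a common source, so any set of entries of $Z'$ carries just $O(1/N)$ nats per entry about $x$. Talagrand's inequality turns this information bound into a small correction.

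\smallskip\noindent\textbf{From most pairs to all pairs.}
A single wrong sign can destroy domination. We therefore first fix some coordinates, so that each pair is either constant in every family or nearly unconstrained in half of them. We also let each batch see only a noisy copy of the pattern and of the reservoir. Hypercontractivity then upgrades second-moment bounds to bounds that hold for all pairs at once.

\section{Upper bounds}

\subsection{Streaming with $\widetilde O(f^{2/5}n)$ space}\label{sec:stream}

We use the cut amplification property of~\cite[Lemmas 4.1 and 4.3, Remark 4.1]{PT}.

\begin{lemma}[\cite{PT}]\label{lem:amp}
For every integer $1\le t<n/4$ there are vectors $b_1,\dots,b_n\in\{0,1\}^{O(t\log n)}$ with the following property. Let $S\subseteq[n]$, and let $K\subseteq S\times S^c$ satisfy $0<|K|\le3t^2/4$. Then $Q=\sum_{(u,v)\in K}b_ub_v^{\mathsf T}$ has an entry $Q_{ij}>0$ with $Q_{ji}=0$.
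\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $\varepsilon=f^{-1/5}/4$ and $t=\lceil\sqrt{8\varepsilon f}\rceil$. If $t\ge n/4$, store all multiplicities. Otherwise maintain $s_u=\sum_vG_{uv}b_v$ for every vertex $u$, where $G$ is the current graph. Also maintain one $\varepsilon$-sparsifier of the inserted edges and one of the deleted edges. This takes $\widetilde O(f^{2/5}n)$ bits.

Declare a cut $S$ empty if $\sum_{u\in S}b_us_u^{\mathsf T}$ is symmetric and the value of $S$ in the first sparsifier exceeds its value in the second by at most $2\varepsilon f$. Let $d\le f$ be the number of deleted crossing edges and $b$ the number of surviving ones. Edges inside $S$ contribute a symmetric matrix, so both tests pass when $b=0$. Suppose that $b>0$ and the matrix is symmetric. Multiplicities do not change the zero pattern of $Q$, so Lemma~\ref{lem:amp} gives $b>3t^2/4\ge6\varepsilon f$. The difference between the two estimates is then at least $(1-\varepsilon)b-2\varepsilon d>2\varepsilon f$. Hence exactly the empty cuts are declared empty, and they determine the components.
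\end{proof}

\subsection{Multigraph oracles with $\widetilde O(n^{29/15})$ space}

Let $W=n^{O(1)}$ bound the multiplicities. For a large constant $C$, set
\[
 t=\lceil Cn^{14/15}\rceil,\qquad L=\lceil n/t\rceil,\qquad\varepsilon=t^{-1/2},\qquad k=\lceil\varepsilon n^2\rceil.
\]
Partition $[n]$ into sets $V_1,\dots,V_t$ of size at most $2n/t$. Fix a $\pm1$ matrix $M$ with $O(t\log n)$ rows and $n$ columns such that every $z\in\ker M$ satisfies $\|z\|_2\le\|z\|_1/\sqrt t$. A random sign matrix has this property; this is the bound of Kashin and Garnaev--Gluskin, see~\cite{BDDW}. By Cauchy--Schwarz,
\begin{equation}\label{eq:flat}
 \sum_{v\in U}|z_v|\le\sqrt{|U|/t}\;\|z\|_1\qquad(z\in\ker M,\ U\subseteq[n]).
\end{equation}

\paragraph{Encoding.}
Viewing $G$ as its adjacency matrix, store $MG$ and the vectors $G\mathbf 1_{V_i}$. Next, for each power of two $1\le\ell\le2W$, choose a shift $c_\ell$ and define a multigraph $G^{(\ell)}$ by
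\[
 G^{(\ell)}_e=(G_e+c_\ell)\bmod L\ell .
\]
Call $e$ \emph{exposed} if $G^{(\ell)}_e\ge(L-1)\ell$. A random shift exposes each pair with probability $1/L$, so we can choose $c_\ell$ with at most $nt$ exposed pairs. Store $c_\ell$, the exposed pairs with their multiplicities in $G$, and an $\varepsilon$-sparsifier of $G^{(\ell)}$. The total size is $\widetilde O(nt)$.

\medskip
Suppose that $G$ and $G'$ have the same encoding and that $G$ $S$-dominates $G'$. Give each crossing pair $e$ the weight $D_e\ge0$, where $D=G-G'$, and let $b>0$ be the total weight. Let $K$ consist of the $k$ heaviest crossing pairs of positive weight, or all of them if there are fewer. Let $b_K$ be the weight of $K$.

\begin{claim}\label{cl:heavy}
$b_K\ge b/(5L)$.
\end{claim}
\begin{proof}
If $|K|<k$, then $b_K=b$. Otherwise let $\ell_0$ be the smallest weight in $K$, and take a power of two $\ell\in[\ell_0,2\ell_0)$. Every crossing pair $e\notin K$ has $D_e\le\ell$. If it is exposed in $G'$, then $D_e=0$. If not, adding $D_e$ to its residue does not wrap around. In both cases $G^{(\ell)}_e-G'^{(\ell)}_e=D_e$. For $e\in K$ this difference is at least $-L\ell$.

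The value of the cut in $G^{(\ell)}$ thus exceeds its value in $G'^{(\ell)}$ by at least $b-b_K-kL\ell$. Both values are at most $L\ell n^2/4$ and they share an estimate, so they differ by at most $\varepsilon L\ell n^2\le kL\ell$. Hence $b-b_K\le2kL\ell\le4Lk\ell_0\le4Lb_K$.
\end{proof}

The next claim is a quantitative use of the local balance identity of~\cite{PT}.

\begin{claim}\label{cl:spread}
$b_K\le4(2kn/t^3)^{1/4}\,b$.
\end{claim}
\begin{proof}
We have $MD=0$ and $D\mathbf 1_{V_i}=0$. Let $z^i=D\mathbf 1_{V_i\cap S}\in\ker M$. For $v\notin S$, the entry $z^i_v$ is the weight between $v$ and $V_i\cap S$. For $v\in S$, it is minus the weight between $v$ and $V_i\setminus S$. So $\sum_i\|z^i\|_1=2b$. Moreover, $z=\sum_iz^i$ has $\|z\|_1=2b$, and $|z_v|$ is the total crossing weight at $v$.

Put $j=\sqrt{2kn/t}$, and let $K_i$ be the set of pairs of $K$ whose endpoint in $S$ lies in $V_i$. If $|K_i|\le j$, its weight is at most $\sqrt{j/t}\,\|z^i\|_1$ by~\eqref{eq:flat}. These sets have total weight at most $2b\sqrt{j/t}$. There are at most $k/j$ other indices $i$, and their sets $V_i$ contain at most $2kn/(jt)=j$ vertices in all. By~\eqref{eq:flat} applied to $z$, the crossing weight at these vertices is also at most $2b\sqrt{j/t}$.
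\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
The two claims give $1\le20^4L^4\cdot2kn/t^3=O(n^7/t^{15/2})$, which is false for large $C$. So no multigraph dominates another with the same encoding.

Given the failures $F$, the decoder finds any multigraph $G'\supseteq F$ with the stored encoding and reports the components of $G'-F$. If a cut $S$ is empty in $G'-F$, then $\delta_{G'}(S)\subseteq F\subseteq G$. Since $G$ does not dominate $G'$, we get $\delta_G(S)=\delta_{G'}(S)$, and the cut is empty in $G-F$. The converse is symmetric, so the components agree.
\end{proof}

\section{Lower bound}

Throughout this section, $N$ is a sufficiently large power of $4$, the sets $A,B$ are disjoint and of size $N$, and $E=A\times B$. We set
\[
 p=10\log_2N,\qquad\eta=p^{-12},\qquad\sigma=p^6,\qquad T=p^{19}\sqrt N .
\]
All our lower bounds follow from one combinatorial statement.

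\begin{theorem}\label{thm:sum}
Let $\cF_1,\dots,\cF_T\subseteq\{0,1\}^E$ satisfy $\prod_i|\cF_i|\ge2^{(1-\eta/4)TN^2}$. Then there are $X_i,X_i'\in\cF_i$ and $S\subseteq A\cup B$ such that $\sum_iX_i$ $S$-dominates $\sum_iX_i'$. Moreover, for every $j\le T$, all entries of $\sum_{i\le j}(X_i-X_i')$ have absolute value at most $p^{18}$.
\end{theorem}

\subsection{From sums of dense families to space bounds}

\begin{proof}[Proof of Theorem~\ref{thm:passes} from Theorem~\ref{thm:sum}]
An oracle for one failure needs $n-1$ bits, since it can tell which edges of a path are doubled. So assume that $f$ exceeds a large constant. Let $N$ be the largest power of $4$ with $2N\le n$ and $(T+1)N^2\le f$. Then $N=\widetilde\Omega(\min\{f^{2/5},n\})$.

Take $k=\lfloor n/(2N)\rfloor$ disjoint \emph{blocks}, each a copy of $A\cup B$ with one vertex chosen as its root. Let $G_0$ consist of a clique on each block and a path through the roots and the vertices outside the blocks. The input is $G_0$ followed by $T$ batches. Each batch is an arbitrary subset of the $k$ copies of $E$, listed in a fixed order.

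Suppose that $rs\le\eta kN^2/4$. The \emph{transcript} of an input lists the memory after every batch in every pass. Some transcript is shared by at least $2^{TkN^2-rTs}\ge2^{(1-\eta/4)TkN^2}$ inputs. These inputs form a product $\mathcal B_1\times\dots\times\mathcal B_T$, because an input has this transcript exactly when each batch, in each pass, takes the prescribed memory before it to the prescribed memory after it. The size of $\mathcal B_i$ is at most the product of the sizes of its projections to the blocks. Hence, for some block, the projections $\cF_1,\dots,\cF_T$ satisfy the hypothesis of Theorem~\ref{thm:sum}.

Extend the resulting $X_i$ and $X_i'$ to members of $\mathcal B_i$. This gives inputs $G,G'$ with the same final memory. By replacing $S$ with its complement in the block if necessary, assume that $S$ avoids the root. Then $G$ $S$-dominates $G'$, and $F=\delta_{G'}(S)$ is a valid query for both graphs, with $|F|\le(T+1)N^2\le f$. The graph $G'-F$ is disconnected. The graph $G-F$ is connected, since $G_0$ connects each side of the cut and some crossing edge survives. This contradiction shows that $rs>\eta kN^2/4\ge\eta nN/16$.
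\end{proof}

The memory of a streaming algorithm after the insertions is an oracle for the subsequent deletions. So the case $r=1$, together with Section~\ref{sec:stream}, proves Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:quadratic} from Theorem~\ref{thm:sum}]
Use a single block with $n/8<N\le n/2$. First insert $G_0$ and $p^{18}$ further copies of every pair in $E$, and call this graph $G'$. Consider the streams that continue by inserting and then deleting a set $Y_i\subseteq E$, for $i=1,\dots,T$. Record the memory after each of these $2T$ phases. As before, the tuples $(Y_i)$ with the most common transcript form a product $\cF_1\times\dots\times\cF_T$ of size at least $2^{TN^2-2Ts}$. If $s\le\eta N^2/8$, Theorem~\ref{thm:sum} applies.

The stream that inserts $X_i$ and deletes $X_i$ in round $i$ ends at $G'$. The stream that inserts $X_i$ and deletes $X_i'$ has the same transcript and ends at $G=G'+\sum_i(X_i-X_i')$. By the bound on partial sums, its multiplicities on $E$ stay between $1$ and $2p^{18}+2$ during these rounds. It is therefore valid, and $G\supseteq G_0$. Take $S$ to avoid the root and append the deletion of $\delta_{G'}(S)$ to both streams. One final graph is connected and the other is not, a contradiction. Both streams have length $O(TN^2)$.
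\end{proof}

The rest of the section proves Theorem~\ref{thm:sum}. From now on we identify $\{0,1\}$ with $\{\pm1\}$ by $y\mapsto2y-1$, which doubles all differences.

\subsection{Fixing the constrained pairs}

\begin{definition}
Let $\cF\subseteq\{\pm1\}^E$ be nonempty, let $X$ be uniform in $\cF$, and let $Z\sim\cN(0,\sigma^2I)$ be independent of $X$. For $J\subseteq E$, we call $\cF$ \emph{$J$-regular} if its members agree outside $J$ and
\begin{equation}\label{eq:reg}
 \Ent(X_U\mid X+Z)\ge(\ln2-2\eta)|U|\qquad\text{for every }U\subseteq J.
\end{equation}
\end{definition}

The next lemma is a variant of the restriction argument that produces blockwise-dense sources~\cite{GLMWZ}. It treats all the families together.

\begin{lemma}\label{lem:reg}
Under the hypothesis of Theorem~\ref{thm:sum}, there are sets $J_i\subseteq E$ and $J_i$-regular families $\cF_i'\subseteq\cF_i$ such that $J^*=\bigcup_iJ_i$ is nonempty and every $e\in J^*$ lies in at least $T/2$ of the sets $J_i$.
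\end{lemma}
\begin{proof}
Consider all choices of sets $J_i$ and nonempty families $\cF_i'\subseteq\cF_i$ whose members agree outside $J_i$. With $X_i$ uniform in $\cF_i'$, take a choice that maximizes
\[
 \Psi=\sum_i\Ent(X_i\mid X_i+Z)-(\ln2-2\eta)\sum_i|J_i|-\eta T\,|J^*|.
\]
The capacity bound for the Gaussian channel gives $\Inf(X_i;X_i+Z)\le N^2/(2\sigma^2)=\eta N^2/2$. So the choice $\cF_i'=\cF_i$, $J_i=E$ has $\Psi\ge(-\tfrac14-\tfrac12+2-1)\eta TN^2>0$. If $J^*$ is empty, then $\Psi=0$. Hence $J^*$ is nonempty at the maximum.

For $U\subseteq J_i$, the chain rule gives
\[
 \Ent(X_i\mid X_i+Z,\,X_{i,U})=\Ent(X_i\mid X_i+Z)-\Ent(X_{i,U}\mid X_i+Z).
\]
Thus we can fix the coordinates in $U$ to some value, and remove $U$ from $J_i$, while lowering the $i$th entropy term by at most $\Ent(X_{i,U}\mid X_i+Z)$. The other terms of $\Psi$ rise by at least $(\ln2-2\eta)|U|$. Maximality therefore implies~\eqref{eq:reg}.

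Finally, suppose that $e$ lies in exactly $k\ge1$ of the sets $J_i$. Fixing $e$ in these $k$ families in the same way changes $\Psi$ by at least $-k\ln2+(\ln2-2\eta)k+\eta T=\eta(T-2k)$. So $k\ge T/2$.
\end{proof}

\subsection{Two coupling lemmas}

The usual tensorization of Fact~\ref{f:tal} bounds the total cost of a coupling. We need a bound for every coordinate, and obtain it by randomizing the order in which the coordinates are coupled.

\begin{lemma}[Coordinatewise transport]\label{lem:transport}
Let $\gamma=\cN(0,\tau^2)$, let $W$ be a random variable with finitely many values, and let $V$ be a random vector in $\mathbb R^E$. Suppose that
\[
 \E_W\,\KL\bigl(\mathrm{law}(V_U\mid W)\,\big\|\,\gamma^{\otimes U}\bigr)\le\kappa|U|\qquad\text{for every }U\subseteq E.
\]
Then, using additional independent randomness, we can define $V^*\sim\gamma^{\otimes E}$, independent of $W$, with $\E(V_e-V_e^*)^2\le2\tau^2\kappa$ for every $e\in E$.
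\end{lemma}
\begin{proof}
Fix an ordering $e_1,e_2,\dots$ of $E$. Let $F_j$ be the conditional distribution function of $V_{e_j}$ given $W,V_{e_1},\dots,V_{e_{j-1}}$. It is almost surely continuous, as the relative entropy is finite. Put $V^*_{e_j}=\tau\Phi^{-1}(F_j(V_{e_j}))$. Given $W$ and the earlier coordinates, this variable has law $\gamma$. So $V^*$ has law $\gamma^{\otimes E}$ and is independent of $W$. Write $c_e=\E(V_e-V_e^*)^2$. By Fact~\ref{f:tal} and the chain rule,
\[
 c_{e_1}+\dots+c_{e_j}\le2\tau^2\kappa j\qquad\text{for every }j.
\]
Given any probability vector $w$ on $E$, order the coordinates by decreasing weight. Summation by parts then gives $\sum_ew_ec_e\le2\tau^2\kappa$. By the minimax theorem, there is a distribution on orderings under which the average of $c_e$ is at most $2\tau^2\kappa$ for every $e$. Draw the ordering from this distribution, independently of everything else.
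\end{proof}

We next extract a sign pattern from a Gaussian matrix. Let $\xi\in\mathbb R^{A\times B}$ have independent standard Gaussian entries, let $\beta\in\{\pm1\}^B$ be uniform and independent of $\xi$, and put
\begin{equation}\label{eq:x}
 \alpha=\sgn(\xi\beta),\qquad x=(\alpha,\beta).
\end{equation}
Then $x$ is uniform in $\{\pm1\}^{A\cup B}$. Given $\beta$, the Gaussians $\xi_{ab}$ and $(\xi\beta)_a$ have correlation $\beta_b/\sqrt N$. The signs of two centered Gaussians with correlation $c$ have correlation $\frac2\pi\arcsin c$. Since the rows of $\xi$ are independent,
\begin{equation}\label{eq:signal}
 \E[\sgn\xi_{ab}\mid x]=\theta\alpha_a\beta_b,\qquad\text{where}\quad\theta=\frac2\pi\arcsin\frac1{\sqrt N}\in\Bigl[\frac2{\pi\sqrt N},\frac1{\sqrt N}\Bigr].
\end{equation}

\begin{lemma}[Dilution]\label{lem:dilute}
Let $W$ be a random variable such that $\beta$ is independent of $(\xi,W)$.
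\begin{enumerate}
\item[(a)] $\Inf(x;W)\le\Inf(\xi;W)/N$.
\item[(b)] If $W$ is real with mean zero, then $\|\E[W\mid x]\|_2\le\|W\|_2/\sqrt N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h_1,\dots,h_N$ be the rows of a Hadamard matrix. For a fixed sign vector $\beta_0$, the entrywise products $\beta_0\circ h_j$ are orthogonal. Hence the vectors $\alpha^j=\sgn(\xi(\beta_0\circ h_j))$ are independent. It follows that
\[
 \sum_j\Inf(\alpha^j;W)\le\Inf(\alpha^1,\dots,\alpha^N;W)\le\Inf(\xi;W).
\]
In case (b), the spaces of mean-zero functions of the different $\alpha^j$ are orthogonal, so Bessel's inequality gives $\sum_j\|\E[W\mid\alpha^j]\|_2^2\le\|W\|_2^2$.

Now average over a uniform $\beta_0$. Each $\beta_0\circ h_j$ is uniform. So each term of the first sum averages to $\Inf(\alpha;W\mid\beta)=\Inf(x;W)$, and each term of the second to $\|\E[W\mid x]\|_2^2$.
\end{proof}

\subsection{A single batch}

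The following lemma is the heart of the proof. It writes a difference of two members of a regular family as a difference of two Gaussians plus a small biased correction.

\begin{lemma}\label{lem:step}
Let $\cF$ be $J$-regular. There is a joint distribution of a uniform sign vector $x=(\alpha,\beta)$, members $X,X'\in\cF$, and vectors $Z,Z^*,u\in\mathbb R^E$ such that
\begin{equation}\label{eq:step}
 X-X'=Z^*-Z+u,
\end{equation}
and the following hold for every $e=(a,b)\in E$.
\begin{enumerate}
\item[(i)] Each of $Z$ and $Z^*$ has law $\cN(0,\sigma^2I)$, and each is independent of $x$.
\item[(ii)] $\|u_e\|_2\le2p^6/\sqrt N$, $\ \|u_e\|_4\le3p^6$, and $\Pr[|u_e|>p^7]\le4\exp(-p^2/8)$.
\item[(iii)] $\bigl\|\E[u_e\mid x]-\mathbf 1_{e\in J}\,\theta\alpha_a\beta_b\bigr\|_2\le5p^{-2}/\sqrt N$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Coupling the family to a Gaussian matrix.}
Let $X$ be uniform in $\cF$, and let $g$ be an independent standard Gaussian vector. Put $V_e=X_e|g_e|$ for $e\in J$, and $V_e=g_e$ otherwise. The relative entropy of $V_U$ with respect to the standard Gaussian is $|U\cap J|\ln2-\Ent(X_{U\cap J})$, which is at most $2\eta|U|$ by~\eqref{eq:reg}. Lemma~\ref{lem:transport}, with $W$ constant, gives a standard Gaussian matrix $\xi$ with $\E(\xi_e-V_e)^2\le4\eta$ for every $e$. If $e\in J$ and $X_e\ne\sgn\xi_e$, then $|\xi_e-V_e|\ge|\xi_e|$. Hence, for $e\in J$,
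\begin{equation}\label{eq:agree}
 \Pr[X_e\ne\sgn\xi_e]\le\Pr[|\xi_e|\le p^{-4}]+4\eta p^8\le5p^{-4}.
\end{equation}

\emph{Resampling.}
Draw $Z\sim\cN(0,\sigma^2I)$ independently of $(X,\xi)$, and let $Y=X+Z$. Using fresh randomness, draw $X'$ from the conditional law of $X$ given $Y$. The pairs $(X',Y)$ and $(X,Y)$ have the same law, so
\[
 Z'=Y-X'=Z+X-X'
\]
has law $\cN(0,\sigma^2I)$. Finally, draw $\beta$ independently of everything so far, and define $x$ by~\eqref{eq:x}. Note that $Z$ is independent of $x$.

\emph{The correction.}
For $U\subseteq E$, the vector $Z'_U$ is a function of $Z$ and $(X-X')_U$. The former is independent of $\xi$, and the latter takes at most $3^{|U|}$ values. Therefore
\[
 \Inf(\xi;Z'_U)\le\Inf\bigl(\xi;(X-X')_U\mid Z\bigr)\le|U|\ln3 .
\]
Since $Z'$ is Gaussian, Lemma~\ref{lem:dilute}(a) yields
\[
 \E_x\,\KL\bigl(\mathrm{law}(Z'_U\mid x)\,\big\|\,\cN(0,\sigma^2I_U)\bigr)=\Inf(x;Z'_U)\le\frac{|U|\ln3}N .
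\]
Lemma~\ref{lem:transport}, now with $W=x$, gives $Z^*\sim\cN(0,\sigma^2I)$ independent of $x$ such that $u=Z'-Z^*$ satisfies $\E u_e^2\le2\sigma^2(\ln3)/N$. This proves~\eqref{eq:step}, (i), and the first bound in (ii). The other two bounds hold because $u_e$ is a difference of two variables with law $\cN(0,p^{12})$.

\emph{The bias.}
By~\eqref{eq:step} and (i), $\E[u_e\mid x]=\E[X_e-X'_e\mid x]$. This vanishes for $e\notin J$, so let $e\in J$ and put $m=\E[X_e\mid Y]$. A sign with mean $m$ has entropy at most $\ln2-m^2/2$. So~\eqref{eq:reg} with $U=\{e\}$ gives $\E m^2\le4\eta$. Given $Y$, the variable $X'$ is independent of $x$, and thus $\E[X'_e\mid x]=\E[m\mid x]$. Together with~\eqref{eq:signal}, this gives
\[
 \E[u_e\mid x]-\theta\alpha_a\beta_b=\E[W\mid x],\qquad\text{where}\quad W=X_e-\sgn\xi_e-m .
\]
Here $\E W=0$, and $\|W\|_2\le\sqrt{20}\,p^{-2}+2p^{-6}\le5p^{-2}$ by~\eqref{eq:agree}. Lemma~\ref{lem:dilute}(b) proves (iii).
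\end{proof}

\subsection{Combining the batches}

Take the families $\cF_i'$ and the sets $J_i$ from Lemma~\ref{lem:reg}, and let $P_i$ be the distribution that Lemma~\ref{lem:step} gives for $\cF_i'$. Set $\rho=p^{-1/2}$ and $\lambda=p^{-9}$. Draw a uniform sign vector $x^*=(\alpha^*,\beta^*)$ and an independent \emph{reservoir} $R_0\sim\cN(0,\sigma^2\lambda^{-2}I)$ in $\mathbb R^E$. For $i=1,\dots,T$, do the following with fresh randomness.
\begin{enumerate}
\item[(1)] Draw $x_i$ that is $\rho$-correlated with $x^*$.
\item[(2)] Put $Z_i=\lambda^2R_{i-1}+\sigma\sqrt{1-\lambda^2}\,g_i$, where $g_i$ is standard Gaussian.
\item[(3)] Draw $(X_i,X_i',Z_i^*,u_i)$ from $P_i$ conditioned on $(x,Z)=(x_i,Z_i)$.
\item[(4)] Put $R_i=R_{i-1}-Z_i+Z_i^*$.
\end{enumerate}

\begin{claim}\label{cl:stationary}
For every $i$, the reservoir $R_i$ has law $\cN(0,\sigma^2\lambda^{-2}I)$ and is independent of $x^*$. For $i\ge1$, the tuple $(x_i,X_i,X_i',Z_i,Z_i^*,u_i)$ has law $P_i$.
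\end{claim}
\begin{proof}
Assume the first statement for $i-1$, and condition on $(x^*,x_i)$. The vectors $R_{i-1}$ and $Z_i$ are jointly Gaussian, and both the covariance of $Z_i$ and its cross-covariance with $R_{i-1}$ equal $\sigma^2I$. So $Z_i\sim\cN(0,\sigma^2I)$ is independent of $R_{i-1}-Z_i$. As $x_i$ is marginally uniform, $(x_i,Z_i)$ has the law of $(x,Z)$ under $P_i$, which proves the second statement.

Under the same conditioning, $Z_i^*$ has law $\cN(0,\sigma^2I)$ by Lemma~\ref{lem:step}(i). It is generated from $Z_i$ and fresh randomness, so it too is independent of $R_{i-1}-Z_i$. Hence $R_i$ has the same conditional law as $R_{i-1}$.
\end{proof}

By~\eqref{eq:step}, the Gaussian terms telescope:
\begin{equation}\label{eq:telescope}
 \sum_{i\le j}(X_i-X_i')=R_j-R_0+\sum_{i\le j}u_i .
\end{equation}
Let $\bar u_{i,e}=u_{i,e}\mathbf 1_{|u_{i,e}|\le p^7}$, and let $\cG_i$ be the history through step $i$, including $x^*$ and $R_0$.

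\begin{claim}\label{cl:drift}
Fix $i$ and $e=(a,b)$. With probability at least $1-2N^{-10}$,
\[
 \Bigl|\E[\bar u_{i,e}\mid\cG_{i-1}]-\mathbf 1_{e\in J_i}\frac\theta p\,\alpha_a^*\beta_b^*\Bigr|\le\frac{12p^{-2}}{\sqrt N}
 \qquad\text{and}\qquad
 \E[\bar u_{i,e}^2\mid\cG_{i-1}]\le\frac{4p^{13}}{\sqrt N}.
\]
\end{claim}
\begin{proof}
Write $\mathsf T=\mathsf T_{\rho,\lambda}$. By steps (1) and (2), every square-integrable function $\psi$ satisfies
\[
 \E[\psi(x_i,Z_i/\sigma)\mid\cG_{i-1}]=(\mathsf T\psi)(x^*,\lambda R_{i-1}/\sigma).
\]
By Claim~\ref{cl:stationary}, the argument on the right is distributed as in Fact~\ref{f:hyp}.

Under $P_i$, regard $\psi=\E[\bar u_e\mid x,Z]$ as a function of $(x,Z/\sigma)$. By step (3), the displayed quantity for this $\psi$ is $\E[\bar u_{i,e}\mid\cG_{i-1}]$. Decompose $\psi=\psi_0+\psi_1+\psi_2+\psi_3$, where
\begin{align*}
 \psi_0&=\mathbf 1_{e\in J_i}\theta\alpha_a\beta_b, &\psi_1&=\E[u_e\mid x]-\psi_0,\\
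 \psi_2&=\E[u_e\mid x,Z]-\E[u_e\mid x], &\psi_3&=\E[\bar u_e-u_e\mid x,Z].
\end{align*}
We have $\mathsf T\psi_0=\rho^2\psi_0=\psi_0/p$. Fact~\ref{f:hyp} and Lemma~\ref{lem:step} bound the other terms:
\begin{align*}
 \|\mathsf T\psi_1\|_p&\le\|\psi_1\|_2\le5p^{-2}/\sqrt N,\\
 \|\mathsf T\psi_2\|_p&\le(\lambda/\rho)\|u_e\|_2\le2p^{-5/2}/\sqrt N,\\
 \|\mathsf T\psi_3\|_p&\le\|u_e\|_4\Pr[|u_e|>p^7]^{1/4}=N^{-\omega(1)}.
\end{align*}
The second line uses that $\psi_2$ has mean zero for every fixed $x$. The three bounds sum to at most $6p^{-2}/\sqrt N$. By Markov's inequality, a variable exceeds twice its $L^p$ norm in absolute value with probability at most $2^{-p}=N^{-10}$. This gives the first assertion.

For the second, apply Fact~\ref{f:hyp} to $\E[|u_e|\mid x,Z]$, whose $L^2$ norm is at most $2p^6/\sqrt N$. Except with probability $N^{-10}$, we get $\E[|u_{i,e}|\mid\cG_{i-1}]\le4p^6/\sqrt N$. Now use $\bar u_{i,e}^2\le p^7|u_{i,e}|$.
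\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
There are $TN^2=o(N^3)$ pairs $(i,e)$. So with probability $1-o(1)$, the conclusions of Claim~\ref{cl:drift} hold for all of them, every $u_{i,e}$ equals $\bar u_{i,e}$, and every entry of $R_0,\dots,R_T$ has absolute value at most $p\sigma/\lambda=p^{16}$.

For each $e$, consider the martingale
\[
 M_{j,e}=\sum_{i\le j}\bigl(\bar u_{i,e}-\E[\bar u_{i,e}\mid\cG_{i-1}]\bigr).
\]
Its increments are bounded by $2p^7$. On the event above, its conditional variances sum to at most $4p^{13}T/\sqrt N=4p^{32}$. By Fact~\ref{f:fre}, the probability that the event holds and $\max_j|M_{j,e}|\ge p^{17}$ is at most $2\exp(-p^2/9)=N^{-\omega(1)}$. Fix an outcome in which the event holds and all these martingales stay below $p^{17}$ in absolute value.

Let $k_e(j)$ be the number of $i\le j$ with $e\in J_i$. By~\eqref{eq:telescope}, for all $j$ and $e=(a,b)$,
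\begin{equation}\label{eq:final}
 \Bigl|\sum_{i\le j}(X_{i,e}-X'_{i,e})-k_e(j)\frac\theta p\,\alpha_a^*\beta_b^*\Bigr|\le2p^{16}+12p^{17}+p^{17}\le14p^{17}.
\end{equation}
Since $k_e(j)\theta/p\le p^{18}$, all partial sums are bounded by $2p^{18}$. This is the required bound after returning to $\{0,1\}$ entries.

Let $D=\sum_{i\le T}(X_i-X_i')$. If $e\notin J^*$, then $e$ is constant in every $\cF_i'$, so $D_e=0$. If $e\in J^*$, then Lemma~\ref{lem:reg} and~\eqref{eq:signal} give $k_e(T)\theta/p\ge p^{18}/\pi>14p^{17}$. By~\eqref{eq:final}, $D_e$ is then nonzero and has sign $\alpha_a^*\beta_b^*$.

As $J^*$ is nonempty, $D\ne0$. We may assume that $D$ has a positive entry; otherwise exchange every $X_i$ with $X_i'$ and negate $\alpha^*$. Put
\[
 S=\{a\in A:\alpha_a^*=1\}\cup\{b\in B:\beta_b^*=-1\}.
\]
A pair $(a,b)$ crosses $S$ exactly when $\alpha_a^*\beta_b^*=1$. So $D$ is nonnegative on all crossing pairs and positive on at least one. That is, $\sum_iX_i$ $S$-dominates $\sum_iX_i'$.
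\end{proof}

\end{document}
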